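\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bh}{\mathbf h}
\newcommand{\tO}{\widetilde O}

\title[Yamabe equation in the absence of symmetries]{Infinitely many solutions to the Yamabe equation in the absence of symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Yamabe equation has sign-changing solutions of arbitrarily large energy on every closed Riemannian manifold of dimension at least seven with positive Yamabe constant. We assume no symmetry, no nondegeneracy, and nothing about the Weyl tensor. The solutions consist of many bubbles arranged along a bundle of nearly parallel circles. The cross-section of the bundle is a periodic orbit of an $N$-body problem which lies on no algebraic hypersurface of low degree. This property allows the Weyl tensor to have an arbitrary zero set.
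\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$ with scalar curvature $S_g$. A positive solution to the Yamabe equation
\begin{equation}\label{Y}
L_gu:=-\Delta_gu+\tfrac{n-2}{4(n-1)}S_gu=|u|^{\frac4{n-2}}u\quad\text{on }M\tag{Y}
\end{equation}
defines a conformal metric of constant scalar curvature. Put $2^*=\frac{2n}{n-2}$ and $Y(M,g)=\inf_{u\ne0}\int uL_gu/\|u\|_{2^*}^2$. By the work of Yamabe, Trudinger, Aubin and Schoen, a positive solution exists whenever $Y(M,g)>0$; see \cite{LP}.

Since \eqref{Y} is odd and variational, one expects infinitely many solutions once they are allowed to change sign. The obstacle is the lack of compactness, and the usual remedy is symmetry. Ding \cite{Di} found infinitely many solutions on the round sphere. Group actions and isoparametric functions were used in \cite{CF,FP}. Corro, Fern\'andez and Perales \cite{CFP} obtained infinitely many solutions in the presence of any nontrivial closed singular Riemannian foliation with positive dimensional leaves along which $S_g$ is constant.

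A general metric has no such structure. Ammann and Humbert \cite{AH} found one sign-changing solution when $n\ge11$ and $g$ is not locally conformally flat; see also \cite{CPT}. Their minimization problem can fail to have a minimizer when $n\le10$ \cite{PV2}. V\'etois \cite{Ve} found infinitely many solutions on locally conformally flat manifolds of dimension $n\ge7$, for potentials strictly below the one in \eqref{Y}. Premoselli and V\'etois \cite{PV} constructed special metrics, with $n\ge11$, for which \eqref{Y} has infinitely many solutions.

We show that for $n\ge7$ positivity of the Yamabe constant is the only hypothesis needed.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge7$ with $Y(M,g)>0$. Then \eqref{Y} has a sequence of sign-changing solutions with $\int_M|u|^{2^*}\to\infty$.

More precisely, if $(M,g)$ is not conformal to the round sphere, then for every large integer $m$ there is a sign-changing solution $u_m$ with
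\[
\int_M|u_m|^{2^*}dV_g=m\,Y(\Sp^n)^{n/2}+E_0+o(1).
\]
Here $E_0=Y(M,g)^{n/2}$ if there is a point at which the Weyl tensor $\W$ satisfies $\nabla^i\W=0$ for all $0\le i\le\frac{n-9}2$, and $E_0=0$ otherwise.
\end{theorem}

\begin{remark}
The condition on $\W$ is empty for $n=7,8$. The restriction $n\ge7$ enters in several error estimates, and we do not treat lower dimensions.
\end{remark}

It is asked in \cite{CFP} whether there are solutions invariant under one foliation but not under a coarser one. When the finer foliation is the one by points we get the following answer.

\begin{corollary}\label{cor}
Let $\mathcal F$ be a singular Riemannian foliation on $M$ with positive dimensional leaves. Then only finitely many of the solutions $u_m$ are $\mathcal F$-invariant.
\end{corollary}

Our starting point is the crown solution of del Pino, Musso, Pacard and Pistoia \cite{DMPP}, which consists of one bubble and a circle of small bubbles of the opposite sign. The plan is to place such an object in a small ball of $M$ and to maximize the energy over all placements. The Weyl tensor lowers the energy of a bubble, so the maximum should stay where the geometry is a small perturbation. However, a circle can lie in the zero set of $\W$. The perturbation can then be small while its transversal second derivatives are large, and the argument breaks down. We replace the circle by a bundle of circles whose cross-section is so rich that $\W$ cannot be small at all the bubbles without being small around them.

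Several ingredients have precedents. Solutions on $\R^n$ with parallel circles of bubbles, at the mutual distance used here, are due to Medina and Musso \cite{MM}; see also \cite{LiS}. The Fourier analysis of a circle of bubbles comes from Musso and Wei \cite{MW}. Liu and Sun \cite{LiuS} extend it to two circles, where a resonance appears if $n-1$ is a square. We avoid this resonance by letting the cross-section pulsate. Crowns were used as building blocks for the Brezis--Nirenberg problem in \cite{SWY}. The interaction of $\W$ with a sign-changing bubble was identified by Premoselli and Robert \cite{PR}. The use of analyticity to glue onto a degenerate solution follows Robert and V\'etois \cite{RV}. The sign of the energy of one bubble goes back to Aubin and, in the form we need, to \cite{Br}; see also \cite{KMS,HJWXZ}.

One case of our proof uses a positive solution, which leaves the following open.

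\begin{question}
Does \eqref{Y} always have infinitely many solutions when $Y(M,g)\le0$?
\end{question}

In Section \ref{s2} we set up the construction, state the main steps and deduce Theorem \ref{main}. Section \ref{s3} constructs the bundles. Section \ref{s4} shows that they detect the Weyl tensor. Section \ref{s5} reduces \eqref{Y} to a finite dimensional problem, with estimates that are uniform in the number of bubbles. Section \ref{s6} solves this problem and ends with the proofs of three auxiliary lemmas.

\section{Proof of Theorem \ref{main}}\label{s2}

By \cite{Di} we may assume that $(M,g)$ is not conformal to the round sphere. We write
\[
\nu=\tfrac{n-2}2,\qquad p=2^*-1<2,\qquad f(u)=|u|^{p-1}u,\qquad D=\lfloor\tfrac{n-5}2\rfloor,
\]
so that $n-6\le2D\le n-5$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $(M,g)$. Unless stated otherwise, $o(1)$ refers to a parameter $k\to\infty$.

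\subsection{Bubbles and bundles}

For $z=(y,\mu)\in\R^n\times(0,\infty)$ let
\[
B_z=(n(n-2))^{\nu/2}\mu^\nu(\mu^2+|\cdot-y|^2)^{-\nu}.
\]
It solves $-\Delta B_z=B_z^p$, and the kernel of the linearized equation is spanned by the derivatives in $z$ \cite{BE}. Given points $z_j=(y_j,\mu_j)$, we write $B_j=B_{z_j}$ and
\[
\kappa_{ij}^2=\frac{\mu_i\mu_j}{\mu_i^2+\mu_j^2+|y_i-y_j|^2}.
\]
This quantity is M\"obius invariant.

Fix a \emph{central bubble} $z_0=(0,\lambda)$. We describe any other $z$ by \emph{spherical coordinates} $(t,x)\in(0,\infty)\times\Sp^n$, where $x=(x',x_{n+1})$ and
\begin{equation}\label{sph}
z=\frac{\lambda\,(x',\delta)}{\sqrt{1+\delta^2}-x_{n+1}},\qquad t=(2\delta)^\nu.
\end{equation}
Let $\bn$ be the north pole. Under the stereographic projection $y=\lambda x'/(1-x_{n+1})$, the function $B_0$ becomes a constant and $B_z$ becomes a bubble of scale $\asymp\delta$ centered at $x$. The interaction of $-B_0$ with small bubbles $B_j$ is governed by
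\[
\G=\sum_jt_j-\sum_{i<j}t_it_j|x_i-x_j|^{2-n}.
\]
We build almost critical points of $\G$ from the following orbit.

\begin{theorem}[Cross-section]\label{cross}
There are $N\ge1$, masses $m_1,\dots,m_N>0$, and a collision-free $2\pi$-periodic solution $Z=(Z_\alpha)$, with $Z_\alpha(\theta)\in\R^{n-1}$, of
\begin{equation}\label{nbody}
Z_\alpha''+Z_\alpha=\sum_{\beta\ne\alpha}m_\beta\frac{Z_\alpha-Z_\beta}{|Z_\alpha-Z_\beta|^{n-1}}
\end{equation}
with the following properties.
\begin{itemize}
\item[(a)] For each $\theta$, no nonzero polynomial of degree at most $2D-4$ vanishes at all the points $Z_\alpha(\theta)$.
\item[(b)] The space $\mathcal K$ of $2\pi$-periodic solutions of the linearized system is spanned by $Z'$, the infinitesimal rotations of $Z$, and the common translations $e\cos\theta$, $e\sin\theta$ with $e\in\R^{n-1}$.
\end{itemize}
\end{theorem}

For large $k$ put
\[
\eps=k^{2-n},\quad \tau=k^{-\frac{n-3}{n-1}},\quad\Lambda=k\tau=k^{\frac2{n-1}},\quad \ell_1=\frac{\sqrt k}\Lambda,\quad\ell_2=\frac k{\sqrt\Lambda}.
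\]
Take integers $k_\alpha=c_\alpha k+O(1)$ and let
\[
\bar t_\alpha=\Big(\sum_{l=1}^{k_\alpha-1}|2\sin(\pi l/k_\alpha)|^{2-n}\Big)^{-1}\asymp\eps .
\]
The constants $c_\alpha>0$ are fixed by
\begin{equation}\label{mass}
\frac{n-3}{2\pi}\,k_\alpha\bar t_\alpha\int_\R(1+s^2)^{-\nu}ds=\nu m_\alpha\tau^{n-1}\big(1+O(1/k)\big).
\end{equation}
The $\alpha$-th \emph{strand} has \emph{beads} $j\in I_\alpha\cong\mathbb Z/k_\alpha$. The set of all beads is $I=\bigsqcup I_\alpha$, and $0$ is a separate index for the central bubble. For phases $\varphi\in(\R/2\pi\mathbb Z)^N$ and displacements $w_j=(w_j^0,w_j^1,w_j^\perp)\in\R\times\R\times\R^{n-1}$, set $\theta_j=\varphi_\alpha+2\pi j/k_\alpha$ and
\[
t_j=\bar t_\alpha(1+w_j^0),\quad x_j=\Big(\sqrt{1-|\zeta_j|^2}\,e^{i(\theta_j+w^1_j)},\zeta_j\Big),\quad\zeta_j=\tau Z_\alpha(\theta_j)+w_j^\perp .
\]
With $w_j'=(w_j^1,w_j^\perp)$, define
\[
\|w\|^2=\sum_{j\in I}\big(|w_j|^2+k^2|w'_{j+1}-w'_j|^2\big).
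\]
Then $\max|w_j'|\lesssim k^{-1/2}\|w\|$. Let $\mathcal B_\varphi$ be the ball $\|w\|<k^{-1}\log k$ in the subspace
\begin{equation}\label{slice}
\sum_{j\in I_\alpha}w_j^1=0\quad(1\le\alpha\le N),\qquad\sum_\alpha\sum_{j\in I_\alpha}w_j^\perp\cdot X_\alpha(\theta_j)=0\quad(X\in\mathcal K).
\end{equation}
Derivatives in $w$ are taken along this subspace.

\subsection{Variational setting}

We give $H^1(M)$ the inner product $\int uL_gu'$. Solutions to \eqref{Y} are the critical points of
\[
J(u)=\tfrac12\int uL_gu-\tfrac1{2^*}\int|u|^{2^*}.
\]
The energy of a flat bubble is $J_\infty=\frac1nY(\Sp^n)^{n/2}$. There are two cases.
\begin{itemize}
\item[(I)] At some point $q_0$, $\nabla^i\W(q_0)=0$ for all $0\le i\le D-2$.
\item[(II)] There is no such point.
\end{itemize}
In case (I) one bead will be replaced by a function $v$ close to a Yamabe minimizer. Let $J_0=\frac1nY(M,g)^{n/2}$, and let $\mathcal M$ be the set of positive solutions with energy $J_0$. The next lemma is proved in Section \ref{aux}.

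\begin{lemma}\label{base}
There are a finite dimensional space $E\subset C^\infty(M)$ and a finite dimensional manifold $\Sigma\supset\mathcal M$ of smooth positive functions with the following properties, where $E_v=E\cap v^\perp$ and $\Gamma=J|_\Sigma-J_0$.
\begin{itemize}
\item[(a)] For $v\in\Sigma$, $J'(v)$ vanishes on $E_v^\perp$, $J''(v)$ is nondegenerate on $E_v^\perp$, and $H^1(M)=T_v\Sigma\oplus E_v^\perp$.
\item[(b)] $\Gamma\ge0$ and $\Gamma^{-1}(0)=\mathcal M$. The small sublevel sets of $\Gamma$ are compact, and on them $\Gamma^{1-\vartheta}\lesssim|d\Gamma|\lesssim\Gamma^{1/2}$ for some $\vartheta>0$.
\end{itemize}
\end{lemma}

In case (II) we set $v=0$ and $\Gamma=J_0=0$.

\smallskip\noindent\emph{Bubbles on $M$.}
Given a metric and a point, there is a conformal metric whose determinant in normal coordinates at that point is $1+O(|y|^{2n})$ \cite[Theorem 5.1]{LP}. The logarithm of the conformal factor is a polynomial in the original normal coordinates, without terms of degree less than two. Its coefficients are universal polynomials in the curvature and its derivatives. So the construction is smooth in the metric and the point, commutes with scaling, and is trivial for flat metrics.

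For $q\in M$ let $\hat g$ be this metric for $(g,q)$, extended to $M$ by a cutoff. Identify a fixed ball of $T_qM\cong\R^n$ with a neighborhood of $q$ by its normal coordinates. By conformal covariance we compute with $\hat g$, we write $L=L_{\hat g}$, and we keep the name $v$ for the transformed function. For small $z_j=(y_j,\mu_j)$, apply the construction again to $(\hat g,y_j)$. This gives a metric $\Omega_j^{2/\nu}\hat g$ with normal coordinates $Y$ at $y_j$. With a fixed radial cutoff $\chi$ in the chart at $q$, define the positive function
\[
U_j=\chi\,\Omega_j\,B_{(0,\mu_j)}(Y)+(1-\chi)\mu_j^\nu .
\]

\smallskip\noindent\emph{Placing a bundle in $M$.}
We arrange that beads near the north pole hardly move when $w$ varies. Fix $c_0>0$ so that the strands are $10c_0\tau$ apart and the beads are $10c_0/k$ apart. Choose functions $\chi_j\ge0$ on $\Sp^n$, smooth in $\varphi$, with $|\nabla\chi_j|\lesssim k$ and such that, for the bundle with $w=0$:
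\begin{itemize}
\item $\chi_j=1$ within distance $2c_0/k$ of $x_j$;
\item $\sum_{j\in I_\alpha}\chi_j\le1$, with equality within distance $2c_0\tau$ of the $\alpha$-th strand;
\item $\chi_j$ is supported within distance $4c_0\tau$ of its strand, at angles between $\theta_{j-1}$ and $\theta_{j+1}$.
\end{itemize}
Let $\Xi_j(w)\in\mathfrak{so}(n+1)$ generate the shortest rotation taking $x_j(0)$ to $x_j(w)$. For a linear isometry $R\colon\R^{n+1}\to T_qM\oplus\R$ put
\begin{equation}\label{place}
\tilde x_j=Re^{-\Xi}x_j(w),\qquad\Xi=\sum_i\chi_i(R^{-1}\bn)\,\Xi_i(w).
\end{equation}

In case (II) the parameters are $\xi=(\lambda,q,R,\varphi)$. We take $z_0=(0,\lambda)$, and $z_j$ has spherical coordinates $(t_j,\tilde x_j)$.

In case (I) fix a bead $*\in I$. The parameters are $\xi=(v,q,R,\varphi)$, subject to $v\in\Sigma$ and $Rx_*(0)=\bn$; thus $\tilde x_*=\bn$. There is a unique $z_*$ with $v=B_{z_*}+O(|y|^2)$, and it stays in a compact set. Choose $\lambda\asymp k^{-2}$ so that the first spherical coordinate of $z_*$ is $t_*$. The second one is $\mathsf O\bn$, where $\mathsf O=\mathrm{Id}+O(k^{-2})$ is the shortest rotation with this property. Now $z_j$ has spherical coordinates $(t_j,\mathsf O\tilde x_j)$, and $U_*:=v$.

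In case (II) the condition $j\ne*$ is void. In both cases let $\sigma_0=-1$, let $\sigma_j=1$ for $j\in I$, and put
\[
U=\sum_{j\in I\cup\{0\}}\sigma_jU_j,\qquad r=k\sum_{j\ne*}\mu_j .
\]
In case (I) we have $r\asymp1/k$. In case (II) we only consider $\xi$ for which $r$ is below a small fixed constant. The effect of the geometry is measured by the vectors
\[
\ba_j=\Big(\big(\mu_j^{i+2}\partial^i\W(y_j)\big)_{0\le i\le D-2},\ \mu_j^{D+1}\Big),\qquad\ba=(\ba_j)_{j\ne*},
\]
and by the number $A>0$ with $A^2=|\ba|^2+k^{-n}$. Here $|\cdot|$ is the Euclidean norm. We write $A(\xi)$ for the value at $w=0$, and call $\xi$ \emph{$K$-admissible} if
\[
A(\xi)^2\le Kk^{-n}\quad\text{and}\quad\Gamma(v)\le\eps.
\]
The number $K$ is fixed before $k\to\infty$. Implicit constants do not depend on it.

\subsection{Main steps and proof of Theorem \ref{main}}

\begin{theorem}[Nondegeneracy]\label{nondeg}
Regard $\G$ as a function of $w\in\mathcal B_\varphi$. For large $k$:
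\begin{itemize}
\item[(a)] $\|\G'(0)\|\lesssim\eps/k$, $\|\G''(0)^{-1}\|\lesssim1/\eps$ and $\G''(w)=\G''(0)+o(\eps)$. Moreover $\G(0)=\frac12\sum k_\alpha\bar t_\alpha+o(\eps)$.
\item[(b)] The map $(R,\varphi,w)\mapsto(t_j,Rx_j)_{j\in I}$, with $R\in O(n+1)$, is a submersion into $((0,\infty)\times\Sp^n)^I$.
\end{itemize}
\end{theorem}

The next result is the reason for using bundles.

\begin{theorem}[Detection of the Weyl tensor]\label{detect}
For large $k$:
\begin{itemize}
\item[(a)] If $\xi$ is $K$-admissible, then $\|\partial_w^l\ba\|\lesssim\ell_2^lA$ for $l=1,2$, and $A\asymp A(\xi)$ on $\mathcal B_\varphi$.
\item[(b)] In case (I), $\|\partial_v\ba\|\lesssim A$ whenever $\|w\|\lesssim1/k$. Moreover $A(\xi)$ changes by a bounded factor when $v$ ranges over $\{\Gamma\le\eps\}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Reduction]\label{red}
There are constants $c,C>0$ and smooth functions $\E_k(\varphi)=o(1)$, of oscillation $o(\eps)$, with the following property. For each $K$ and all large $k$ there is a $C^1$ function $\Phi$, defined near the set of $K$-admissible parameters, such that:
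\begin{itemize}
\item[(a)] Each critical point of $\Phi$ gives a solution $u=U+\phi$ to \eqref{Y}, for some $w\in\mathcal B_\varphi$, with $\|\phi\|=o(1)$ and $J(u)=J_0+mJ_\infty+\Phi$. Here $m$ is the number of indices $j\ne*$.
\item[(b)] $-CA(\xi)^2\le\Phi(\xi)-\Gamma(v)-\E_k(\varphi)\le-cA(\xi)^2+Ck^{-n}$.
\item[(c)] In case (I), $\partial_v\Phi\ne0$ wherever $\Gamma(v)\ge k^{-n}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Variational principle]\label{var}
There is $K$ such that $\Phi$ has a $K$-admissible critical point for all large $k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Every large $m$ occurs for some choice of $k$ and $k_\alpha=c_\alpha k+O(1)$. Theorems \ref{red} and \ref{var} give a solution $u_m$ with
\[
\int|u_m|^{2^*}=nJ(u_m)=nJ_0+mnJ_\infty+o(1).
\]
Since $\sum_{i\ne j}\int U_i^pU_j\lesssim k\eps\to0$ and $\|\phi\|\to0$, the rescaling of $u_m$ at $z_j$, $j\ne*$, converges to $\sigma_jB_{(0,1)}$ in $L^1_{\rm loc}$. Hence $u_m$ changes sign.

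Suppose that infinitely many $u_m$ are $\mathcal F$-invariant. Along a subsequence the points $q$ converge. Choose a smooth vector field $X$ tangent to the leaves and nonzero at the limit point. Rescaling the identity $Xu_m=0$ at $z_0$ shows that a directional derivative of $B_{(0,1)}$ vanishes identically, which is false.
\end{proof}

\section{Bundles of bubbles}\label{s3}

\subsection{The cross-section}

\begin{proof}[Proof of Theorem \ref{cross}]
If $n\le10$, then $2D-4\le0$ and we take $N=1$, $Z=0$. Assume that $d:=n-1\ge10$.

\emph{Step 1: a pulsation.} The positive solutions of $\rho''+\rho=\rho^{1-d}$ are periodic. At energy $e$, the substitution $\rho=\sqrt{2e}\,s^{2/d}$ turns the period into
\[
T=\frac4d\int\big(s^{2-4/d}-s^2-b\big)^{-1/2}ds,\qquad b=\tfrac2{d-2}(2e)^{-d/2}.
\]
So $T$ is proportional to the period, at energy $-b/2$, of $s''+\mathsf f(s)=0$, where $\mathsf f(s)=s-(1-\frac2d)s^{1-4/d}$. Note that $\mathsf f''>0>\mathsf f'''$.

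We check Chicone's criterion \cite{Ch}. Let $s_0$ be the positive zero of $\mathsf f$, let $G=\int_{s_0}^s\mathsf f$, and let $\mathsf N=6G\mathsf f'^2-3\mathsf f^2\mathsf f'-2G\mathsf f\mathsf f''$. Then
\[
\mathsf N'=5\mathsf f''(2G\mathsf f'-\mathsf f^2)-2G\mathsf f\mathsf f''',\qquad(2G\mathsf f'-\mathsf f^2)'=2G\mathsf f''.
\]
Thus $\mathsf N'$ has the sign of $s-s_0$, and $\mathsf N>0$ for $s\ne s_0$. Define an increasing function $h$ by $G(h(x))=x^2/2$. Then $h'''=x\mathsf N/\mathsf f^5>0$ for $x\neq0$, so the period $\int_0^{2\pi}h'(a\sin\theta)\,d\theta$ has positive derivative in the amplitude $a$. Hence $dT/de>0$. As $T$ runs from $2\pi/\sqrt d$ to $\pi$, we can fix a solution $\rho$ of period $2\pi/3$.

Let $\mathcal S$ be the set of $\omega$ for which
\begin{equation}\label{hill}
y''+y+(\omega-1)\rho^{-d}y=0
\end{equation}
has a nonzero $2\pi$-periodic solution. This is the spectrum of a Sturm--Liouville problem. Its lowest point is $\omega=0$, with eigenspace $\R\rho$, because $\rho>0$. For $\omega=1$ the solutions are spanned by $\cos$ and $\sin$. For $\omega=d$ the periodic solutions are the multiples of $\rho'$, because $dT/de\ne0$.

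Call a number \emph{safe} if it is negative, or lies in $(0,\delta)$, or lies in $(d^s-\delta,d^s)$ for an integer $1\le s\le n+1$. We fix $\delta>0$ so small that no safe number is in $\mathcal S$.

\emph{Step 2: insertion of equilibria.} Let $\bh$ be a symmetric $d\times d$ matrix. An \emph{equilibrium in the trap $\bh$} consists of distinct points $\zeta_\alpha\in\R^d$ and masses $m_\alpha\ge0$ with
\[
F_\alpha:=\bh\zeta_\alpha-\sum_{\beta\ne\alpha}m_\beta\frac{\zeta_\alpha-\zeta_\beta}{|\zeta_\alpha-\zeta_\beta|^d}=0 .
\]
Its \emph{spectrum} is that of the Jacobian $dF$. The \emph{local trap} at a massless point is $\bh_\alpha=\partial F_\alpha/\partial\zeta_\alpha$. The Jacobian is block triangular. Its diagonal blocks are the local traps and a block for the massive points, which is self-adjoint for the norm $\sum m_\alpha|\dot\zeta_\alpha|^2$. So the spectrum is real.

Suppose that $dF$ is invertible. For some massless points $\zeta_\alpha$, let $(\zeta'_{\alpha\beta},m'_{\alpha\beta})_\beta$ be equilibria in the traps $\bh_\alpha$ with invertible Jacobians. Replace each such $\zeta_\alpha$ by the points $\zeta_\alpha+\epsilon\zeta'_{\alpha\beta}$, with masses $\epsilon^dm'_{\alpha\beta}$. Measure all displacements in units of $\epsilon$ and divide the equations by $\epsilon$. The resulting system is smooth up to $\epsilon=0$. There it is satisfied, and its Jacobian is block triangular. By the implicit function theorem, displacements of size $o(\epsilon)$ give an exact equilibrium. As $\epsilon\to0$, its eigenvalues converge to eigenvalues of the given equilibria, and the local traps at the new massless points converge to those of the inserted equilibria. By uniqueness, reflections which fix all the data are preserved.

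The basic equilibrium is as follows. Let $e$ be a unit eigenvector of $\bh$ with eigenvalue $h>0$. Put a unit mass at $0$ and massless points at $\pm h^{-1/d}e$. The massive block is $\bh$. The local traps are $\bh-h\,\mathrm{Id}+dh\,e\otimes e$. Thus $h$ is multiplied by $d$, and the other eigenvalues are lowered by $h$.

\emph{Step 3: a grid.} Let $\bh=\operatorname{diag}(h_1,\dots,h_d)$ be positive with trace $d$ and with all ratios $h_i/h_{i+1}$ sufficiently small. We claim that for $0\le i\le d$ there is an equilibrium in the trap $\bh$, contained in $\R^i\times\{0\}$, such that:
\begin{itemize}
\item its spectrum is safe;
\item its local traps have eigenvalues $O(h_i)$ on $\R^i$, and an eigenvalue $h_j'\in[h_j-O(h_i),h_j]$ on $e_j$ for each $j>i$;
\item no nonzero polynomial on $\R^i$ of degree at most $n$ vanishes at all its massless points.
\end{itemize}
For $i=0$ take one massless point at the origin, with $h_0=0$.

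To pass from $i-1$ to $i$, work first in one local trap, with eigenvalues $h_j'$. Start from a massless origin, and insert the basic equilibrium in the direction $e_i$ at all massless points, $n$ times in succession. This gives an equilibrium on the $e_i$-axis with $2^n$ massless points. Up to arbitrarily small errors, the eigenvalues which appear are the $h'_j$ and
\[
d^sh_i',\qquad h_j'-(1+d+\dots+d^{s-1})h_i'\quad(j\ne i),\qquad1\le s\le n .
\]
The first is small and positive if $i<d$, and slightly less than $d^s$ if $i=d$. The second is negative if $j<i$, small and positive if $i<j<d$, and slightly less than $d$ if $j=d$. So all are safe.

Now insert these collinear equilibria at all the massless points $a$ of stage $i-1$, with a common $\epsilon$. After the $i$-th coordinate is divided by $\epsilon$, the new massless points converge to a set $\bigcup_a\{a\}\times C_a$ with $\#C_a=2^n$. A polynomial of degree at most $n$ which vanishes on this set vanishes on each line $\{a\}\times\R$, hence identically. This property is open and invariant under linear maps. The claim follows.

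\emph{Step 4: the isotropic trap.} Take a regular simplex with unit edges and vertices $\zeta_1,\dots,\zeta_{d+1}$. Give the first $d$ vertices masses $m_1\ll\dots\ll m_d$ of sum $1$, with center of mass $0$, and let $m_{d+1}=0$. This is an equilibrium in the trap $\mathrm{Id}$. Put $u_{\alpha\beta}=\zeta_\alpha-\zeta_\beta$. The local trap at $\zeta_{d+1}$ is $d\sum_\beta m_\beta\,u_{d+1,\beta}\otimes u_{d+1,\beta}$. It has trace $d$ and eigenvalues $h_i\asymp m_i$, so Step 3 applies to it.

The massive block is the identity on translations. On their orthogonal complement, its Rayleigh quotient is
\[
d\,\frac{\sum m_\alpha m_\beta\big(u_{\alpha\beta}\cdot(\dot\zeta_\alpha-\dot\zeta_\beta)\big)^2}{\sum m_\alpha m_\beta|\dot\zeta_\alpha-\dot\zeta_\beta|^2}\in[0,d].
\]
The value $0$ is attained only by rotations, and $d$ only by the dilation. In the limit $m_d\to1$ the block is triangular, and its eigenvalues other than those of the translations are $0$ and $d$. So for $m_d$ close to $1$, all eigenvalues are safe except those of rotations, translations and the dilation.

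Insert the equilibrium of Step 3 at $\zeta_{d+1}$, and then give every massless point a sufficiently small positive mass. In both operations the rotational kernel is handled by restricting to a slice and solving $F_\alpha=\mathsf S\zeta_\alpha$ with an unknown skew matrix $\mathsf S$. The identity $\sum m_\alpha F_\alpha\cdot\mathsf S\zeta_\alpha=0$ forces $\mathsf S=0$. We obtain an equilibrium $\zeta$ in the trap $\mathrm{Id}$, with positive masses, which lies on no hypersurface of degree at most $n$. Rotations, translations and the dilation still have eigenvalues $0$, $1$ and $d$. All other eigenvalues are safe.

Finally, $Z=\rho\zeta$ solves \eqref{nbody} and satisfies (a). The linearized system splits along the eigenvectors of $dF(\zeta)$ into the equations \eqref{hill}, with $\omega$ the eigenvalue. Step 1 gives (b).
\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Theorem \ref{nondeg}]
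Write $\G=\sum\G_\alpha+\G_\times$, where $\G_\times$ contains the pairs of beads on different strands.

\emph{Step 1: one regular polygon.} The polygon with $\zeta_j=0$ and $w=0$ is critical for $\G_\alpha$, by symmetry and the choice of $\bar t=\bar t_\alpha$. Its Hessian $H_\alpha$ splits into a block in $(w^0,w^1)$ and a block in $\zeta$. Put $\Delta_l=2\pi l/k_\alpha$ and $\mathsf k(\theta)=|2\sin(\theta/2)|^{2-n}$. On the Fourier mode $a$, $|a|\le k_\alpha/2$, the first block is, up to complex conjugation,
\[
-\bar t^2\sum_{l\ne0}\begin{pmatrix}\mathsf k(\Delta_l)\cos a\Delta_l&i\,\mathsf k'(\Delta_l)\sin a\Delta_l\\-i\,\mathsf k'(\Delta_l)\sin a\Delta_l&\mathsf k''(\Delta_l)(1-\cos a\Delta_l)\end{pmatrix}.
\]
For $a=0$ the variable $w^1$ is removed by \eqref{slice}, and the remaining entry is $-\bar t$. For $a\ne0$ use the variables $(\hat w^0,a\hat w^1)$, which correspond to our norm. Put $\omega=2\pi a/k_\alpha$ and $\gamma(\omega)=\sum_{l\ge1}l^{-n}(1-\cos l\omega)$. By dominated convergence, uniformly in $a$, the block is
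\[
-\frac{\bar t}{\gamma''(0)}\left[\begin{pmatrix}\gamma''&-i(n-2)\gamma'/\omega\\i(n-2)\gamma'/\omega&(n-2)(n-1)\gamma/\omega^2\end{pmatrix}+o(1)\right].
\]
The determinant of this matrix is $(n-2)\omega^{-2}\big((n-1)\gamma\gamma''-(n-2)\gamma'^2\big)$. Its limit at $\omega=0$ is negative. For $0<\omega<\pi$,
\[
-\gamma'''(\omega)=\sum_{l\ge1}\frac{\sin l\omega}{l^{n-3}}=\frac1{(n-4)!}\int_0^\infty\frac{s^{n-4}e^{-s}\sin\omega}{|1-e^{-s+i\omega}|^2}\,ds>0 .
\]
Since $(2\gamma\gamma''-\gamma'^2)'=2\gamma\gamma'''$, we get $2\gamma\gamma''<\gamma'^2$ on $(0,\pi]$. So the determinant is negative on $[-\pi,\pi]$, and the first block has an inverse of norm $O(1/\eps)$.

With $b_l=|2\sin(\Delta_l/2)|$, the second block is
\[
(H_\alpha\zeta)_j=2\nu\bar t^2\sum_{l\ne0}b_l^{-n}(\zeta_j\cos\Delta_l-\zeta_{j+l}).
\]
Using $\cos\Delta_l=1-b_l^2/2$, and Taylor's formula for a fixed smooth function $X$, we find
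\begin{gather}
\langle H_\alpha\zeta,\zeta\rangle\ge\eps\Big(c\|\zeta\|^2-C\sum|\zeta_j|^2\Big),\label{gard}\\
(H_\alpha X)_j=-\nu\bar t\,\big((X''+X)(\theta_j)+O(1/k)\big).\label{smooth}
\end{gather}

\emph{Step 2: nearby polygons.} Let $u=(u^0,u')$ be a displacement of the regular polygon. The term of the pair $(j,j+l)$ is $\bar t^2b_l^{2-n}$ times a function, with bounded derivatives, of the vector
\[
\big(u_j,\ u_{j+l},\ (u'_{j+l}-u'_j)/b_l\big).
\]
The squares of these vectors sum over $j$ to $O(\|u\|^2)$. For $u=w+(0,0,\tau Z_\alpha)$ each vector is $O(\tau)$. Hence
\[
\G_\alpha''=H_\alpha+O(\eps\tau)\ \text{ on }\mathcal B_\varphi,\qquad\G_\alpha'|_{w=0}=\tau H_\alpha Z_\alpha+O(\eps\tau^2\sqrt k).
\]
Also $\G_\alpha|_{w=0}=\frac12k_\alpha\bar t_\alpha+O(\eps k\tau^2)$, and $k\tau^2\to0$.

\emph{Step 3: different strands.} For beads on different strands, $|x_i-x_j|\asymp\tau+|\theta_i-\theta_j|$, with the difference of angles taken in $[-\pi,\pi]$. So for $i\notin I_\beta$ and $b\ge0$,
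\begin{equation}\label{crosssum}
\sum_{j\in I_\beta}t_j|x_i-x_j|^{2-n-b}\lesssim\tau^{2-b}.
\end{equation}
In particular $\G_\times=O(\eps k\tau^2)$. At $w=0$ the potential of the $\beta$-th strand and its derivatives at $x_i$ are Riemann sums, with step $\asymp1/k$, of smooth periodic functions varying on the scale $\tau$. They equal the corresponding integrals up to relative errors smaller than any power of $1/\Lambda$. In the integrals, replacing the strand by the straight line through $\tau Z_\beta(\theta_i)$ in the direction of the equator costs a relative error $O(\tau)$. By \eqref{mass}, for $i\in I_\alpha$,
\[
\frac{\partial\G_\times}{\partial w_i^\perp}=\nu\bar t_\alpha\tau\sum_{\beta\ne\alpha}m_\beta\frac{Z_\alpha-Z_\beta}{|Z_\alpha-Z_\beta|^{n-1}}(\theta_i)+O(\eps\tau^2).
\]
The derivatives in $w_i^0$ and $w_i^1$ are $O(\eps\tau^2)$. By \eqref{smooth} and \eqref{nbody}, $\|\G'(0)\|\lesssim\eps\tau^2\sqrt k$. This is at most $\eps/k$ if $n\ge11$. If $n\le10$, then $\G'(0)=0$.

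Next let $\|\dot w\|=1$, and write $\dot w'_j=k^{-1/2}X_\alpha(\theta_j)$ with $X_\alpha$ piecewise linear. Then $X$ is bounded in $H^1$, hence in $C^{1/2}$. By \eqref{crosssum}, the terms of $\G_\times''(\dot w,\dot w)$ which involve $\dot w^0$, or only one derivative of the kernel, are $O(\eps\tau)$. In the remaining terms we may set $w=0$ and replace $X_\beta(\theta_j)$ by $X_\beta(\theta_i)$, at a cost $o(\eps)$. We then pass to integrals over lines as before. Derivatives along the line integrate to zero, so only the normal components $X^\perp$ remain. What is left is, up to $o(\eps)$, the quadratic form of the linearization of the right side of \eqref{nbody}, with the weights $\nu k_\alpha\bar t_\alpha/(2\pi k)$. These weights are asymptotically proportional to $\eps m_\alpha$.

\emph{Step 4: invertibility.} Thus, up to $o(\eps)$, $\G''$ is independent of $w$ and block diagonal. Suppose that its normal block is $o(\eps)$ on a sequence of unit vectors. A subsequence of the corresponding functions $X$ converges uniformly and weakly in $H^1$. Test against smooth functions and use \eqref{smooth} and Step 3. The limit solves the linearization of \eqref{nbody} weakly on a complement of $\mathcal K$. By symmetry of the linearized operator it lies in $\mathcal K$, and by \eqref{slice} it is zero. This contradicts \eqref{gard}, and (a) follows.

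\emph{Step 5: transversality.} For (b) it suffices to show that, for a fixed configuration, the left sides of \eqref{slice} can be varied arbitrarily by rotating the configuration and changing $\varphi$. The available variations of $w$ are these.
\begin{itemize}
\item A change of $\varphi_\alpha$ gives $\dot w^1=-1$ on $I_\alpha$ and $\dot w^\perp=O(\tau)$.
\item A rotation of $\R^2$ with an equal shift of all phases gives $\dot w^1=0$ and $\dot w^\perp=-\tau Z'$.
\item A rotation $\mathsf S$ of $\R^{n-1}$ gives $\dot w^1=0$ and $\dot w^\perp=\tau(\mathsf SZ+o(1))$.
\item The other rotations give $\dot w^1=O(\tau)$, and $\dot w^\perp=e\cos\theta+o(1)$ or $e\sin\theta+o(1)$.
\end{itemize}
The dependence of the coefficients $X_\alpha(\theta_j)$ on $\varphi$ contributes $O(\max|w'_j|)=o(\tau)$ per bead. Divide the second and third variations by $\tau$ and let $k\to\infty$. By Theorem \ref{cross}(b), the limits span $\R^N\times\mathcal K$.
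\end{proof}

\section{Detection of the Weyl tensor}\label{s4}

For a bead $j\ne*$ let $d_j=k^{-2}+|\tilde x_j-\bn|$ and $r_j=\lambda/d_j$, and put $r_0=\lambda$. By \eqref{sph},
\begin{equation}\label{geom}
\mu_j\asymp\frac\lambda{(kd_j)^2},\qquad\lambda+\mu_j+|y_j|\asymp r_j\asymp k\sqrt{\lambda\mu_j}\lesssim r\asymp k\max_{i\ne*}\mu_i .
\end{equation}
For $0<\varrho\lesssim1$ define
\[
\|\W\|_{y,\varrho}=\sum_{i=0}^{D-2}\varrho^i|\partial^i\W(y)|+\varrho^{D-1},\qquad\text{so that}\quad|\ba_j|\asymp\mu_j^2\|\W\|_{y_j,\mu_j}.
\]
By Taylor's formula this quantity controls $\varrho^i|\partial^i\W|$ on $B(y,C\varrho)$ for each $i$, and changes by a bounded factor when $y$ moves by $O(\varrho)$. For $\varrho\le\varrho'$,
\begin{equation}\label{grow}
\|\W\|_{y,\varrho'}\le(\varrho'/\varrho)^{D-2}\|\W\|_{y,\varrho}+\varrho'^{\,D-1}.
\end{equation}
In case (II) we have $\|\W\|_{y,\varrho}\gtrsim\varrho^{D-2}$, so the last term can be absorbed. Apply this to the bubble of largest scale. For $K$-admissible $\xi$ we obtain
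\begin{equation}\label{small}
r^D\lesssim r^2\|\W\|_{0,r}\lesssim k^DA(\xi)\le\sqrt K\,k^{-5/2}\qquad\text{in case (II).}
\end{equation}
Thus $r=o(1)$ in both cases.

\subsection{Motion of the beads}

Consider a curve $w+s\dot w$ with $\|\dot w\|=1$, and let $l=1,2$. We have $|\partial_s^l\Xi_j|\lesssim k^{-1/2}$, and $|\partial_s^l(\Xi_i-\Xi_j)|\lesssim|x_i-x_j|$ for beads on the same strand. The point $\tilde x_j=Re^{-\Xi}e^{\Xi_j}x_j(0)$ does not move if $\Xi=\Xi_j$. By the choice of the $\chi_i$,
\begin{equation}\label{speed}
|\partial_s^l\tilde x_j|\lesssim\begin{cases}k^{-1/2}=\ell_1\tau&\text{always},\\ d_j&\text{if }d_j\le c_0\tau,\\0&\text{if }d_j\le c_0/k.\end{cases}
\end{equation}
These speeds can be much larger than the size of a bead. We therefore differentiate in coordinates which move with the beads.

\begin{lemma}\label{transport}
Consider either such a curve, with $\ell=\ell_1$, or in case (I) a unit speed geodesic $v(s)$ in $\Sigma$, with $\ell=1$. There are bi-Lipschitz maps $\Psi_s$, smooth in $s$ and equal to the identity for $s=0$ and outside the chart, such that at $s=0$, for $l=1,2$ and $j\ne*$,
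\begin{gather*}
|\nabla\partial_s^l\Psi_s|\lesssim\ell^l,\qquad|\partial_s^l\Psi_s(y)|\lesssim\ell^l(\lambda+|y|),\\
\big|\partial_s^l\big(\Psi_s(y_j(0))-y_j(s)\big)\big|+|\partial_s^l\mu_j|\lesssim\ell^l\mu_j .
\end{gather*}
\end{lemma}

\begin{proof}
For a curve in $w$, prescribe $X_l=\partial_s^l\tilde x_j$ at $\tilde x_j$, and $X_l=0$ on $B(\bn,c_0/2k)$. By \eqref{speed} and the bounds preceding it, these data have Lipschitz constant $O(\ell_1)$. Extend them to $\Sp^n$ with the same bound, and project $x+sX_1+\frac{s^2}2X_2$ to the sphere. Conjugate by stereographic projection. Since $|X_l(x)|\lesssim\ell_1|x-\bn|$, the first two bounds follow, and the map is the identity for $|y|\ge Ck\lambda$.

If $d_j\ge c_0/4k$, then $y_j$ differs from the stereographic image of $\tilde x_j$ by $O(\mu_j)$, with derivatives $O(\ell^l\mu_j)$. This gives the third bound. Otherwise $\tilde x_j$ is fixed, so $|\partial_s^ly_j|\lesssim\mu_j$. In this situation either $\Psi_s$ fixes $y_j(0)$, or $|y_j|\lesssim k\lambda\lesssim\mu_j$. The third bound holds again.

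In case (I) the number $\lambda$ and the rotation $\mathsf O$ also vary, and they are all that varies along a curve in $v$. We have $|\partial_s^l\lambda|\lesssim\lambda$, which we follow by composing with a dilation, cut off in the chart. We have $|\partial_s^l\mathsf O|\lesssim k^{-2}$, which moves $z_j$ only at speed $O(\mu_j)$.
\end{proof}

\subsection{Sampling}

Call a bead \emph{far} if $d_j\ge c_0\tau$. For such a bead let $\varrho_j=\lambda\tau/d_j^2$, so that $\mu_j\lesssim\varrho_j\lesssim r_j$. Let $I(j)$ be the set of far beads $i$ with $|x_i-x_j|\le C_0\tau$, where $C_0$ is a large constant. It has $\asymp\Lambda$ elements, and they satisfy $\mu_i\asymp\mu_j$ and $|y_i-y_j|\lesssim\varrho_j$.

\begin{lemma}\label{sample}
For large $k$, every far bead $j$ and every polynomial $P$ of degree at most $D-2$,
\[
\sup_{B(y_j,\varrho_j)}|P|^2\lesssim\frac1\Lambda\sum_{i\in I(j)}|P(y_i)|^2 .
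\]
\end{lemma}

\begin{proof}
Suppose not. Dilate the sphere by $1/\tau$ about the $j$-th bead, and $\R^n$ by $1/\varrho_j$ about $y_j$. Along a subsequence, stereographic projection converges to a M\"obius map $\mathsf M$, and the normalized polynomials converge to some $P\ne0$. The beads of $I(j)$ become equidistributed on sets which contain a segment of each line $\R\times\{Z_\alpha(\theta)\}$, for some $\theta$. So $P\circ\mathsf M$ vanishes on these segments. After its denominator is cleared, it is a nonzero polynomial of degree at most $2D-4$, and it vanishes on the whole lines. This contradicts Theorem \ref{cross}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{detect}]
The case $D=1$ is trivial, so let $D\ge2$. Apply Lemma \ref{sample} to the Taylor polynomial of $\W$ at $y_j$. Then multiply by $\mu_j^4$ and sum. Each $i$ lies in $O(\Lambda)$ of the sets $I(j)$, so
\begin{equation}\label{far}
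\sum_{j\text{ far}}\mu_j^4\|\W\|_{y_j,\varrho_j}^2\lesssim A^2 .
\end{equation}
Here and below the Taylor remainders are harmless. In case (II) they are absorbed, because $\varrho^{D-1}=o(\|\W\|_{y,\varrho})$ for $\varrho\lesssim r$. In case (I) their total is
\[
\lesssim r^{2D-2}\sum_{j\ne*}\mu_j^4\lesssim k^{-2D-6}\le k^{-n}.
\]
If some bead lies within $c_0\tau$ of $\bn$, then $\asymp\Lambda$ far beads have $d_j\asymp\tau$, and \eqref{far} gives
\begin{equation}\label{mid}
\lambda^2\Lambda^{-7/2}\|\W\|_{0,\lambda/\tau}\lesssim A .
\end{equation}

(a) For a far bead, \eqref{speed} gives $|\partial_s^ly_j|\lesssim\ell_1^l\varrho_j+r_j\lesssim\ell_2^l\varrho_j$. The term $r_j\lesssim\varrho_j/\tau$ accounts for the variation of $\lambda$. So $|\partial_s^l\ba_j|\lesssim\ell_2^l\mu_j^2\|\W\|_{y_j,\varrho_j}$, and we use \eqref{far}.

For the central bubble, and for a bead $j\neq *$ with $d_j\le c_0/k$, we have $|\partial_s^ly_j|\lesssim\mu_j$. Hence $|\partial_s^l\ba_j|\lesssim|\ba_j|$.

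For the remaining beads $|\partial_s^ly_j|\lesssim r_j$. By \eqref{grow} and \eqref{mid}, up to Taylor remainders,
\[
|\partial_s^l\ba_j|\lesssim\mu_j^2\|\W\|_{0,r_j}\lesssim(\tau/d_j)^{D+2}\Lambda^{-1/2}A .
\]
These beads lie on one strand and have $d_j\gtrsim1/k$. So the Euclidean norm of their contribution is
\[
\lesssim\Lambda^{D+3/2}A\le\Lambda^{(n-2)/2}A=\ell_2A .
\]
Finally, $A\asymp A(\xi)$ on $\mathcal B_\varphi$ because $\ell_2k^{-1}\log k\to0$.

(b) The vector $\ba$ depends on $v$ only through $z_*$. When $z_*$ varies at bounded speed in a compact set, $\dot y_j=(\dot\lambda/\lambda)y_j+O(\mu_j)$ and $\dot\mu_j=O(\mu_j)$. So both assertions follow if the vector with components
\[
\mu_j^{i+2}\,y_j\cdot\nabla\partial^i\W(y_j),\qquad0\le i\le D-2,
\]
has norm $O(A)$. Far beads have $|y_j|\lesssim\lambda/\tau$ and $\sum\mu_j^4\lesssim\lambda^4\Lambda^{-7}$, so they are covered by \eqref{mid}.

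The other beads are $j=*+l$ with $1\le|l|\lesssim\Lambda$. Since $\|w\|\lesssim1/k$, we have $\tilde x_j-\bn=l\mathbf e+O(l^2k^{-2})$ for a tangent vector $\mathbf e$ of length $\asymp1/k$. Therefore
\[
y_j=\mathbf y/l+O(\lambda),\qquad\mu_j\asymp\lambda/l^2,
\]
for a vector $\mathbf y$ of length $\asymp k\lambda$. Let $P$ be the Taylor polynomial of $\W$ of degree $D-2$ at $0$. Put $\tilde P(Y_1,Y')=\lambda^2P(Y_1\mathbf y+\lambda Y')$ for $Y'\perp\mathbf y$. In these coordinates the beads lie in a bounded set, with $Y_1=1/l+O(1/k)$.

For $1\le l\le D$, the vector $\ba_{*+l}$ bounds all the $Y'$-derivatives of $\tilde P$ at that bead, up to $O(k^{-n/2})$. So it bounds the restriction of $\tilde P$ to the hyperplane $Y_1=\mathrm{const}$ through the bead. By interpolation in $Y_1$, all coefficients of $\tilde P$ are $O(A)$. The operator $y\cdot\nabla$ is invariant under linear maps, and $\lambda\partial_y$ has bounded coefficients in the new coordinates. Hence the components with $j=*+l$ are $O(l^{-4}A)$.
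\end{proof}

\section{Reduction}\label{s5}

In this section $\xi$ is $K$-admissible and $w\in\mathcal B_\varphi$. We work along one of the curves of Lemma \ref{transport}. Every function is composed with $\Psi_s$ before it is differentiated, and integrals are computed after this change of variables. We write $X=\tO(X')$ if
\[
|\partial_s^lX|\lesssim\ell^lX'\quad\text{at }s=0,\quad\text{for }l=0,1,2 .
\]
Let $\rho_j=\mu_j+\operatorname{dist}(\cdot,y_j)$, and $\rho_*=1$. By Lemma \ref{transport} we have $y-y_j=\tO(\rho_j)$, and the coefficients of the metric are $\tO(1)$. In particular $U_j=\tO(U_j)$, and $U_j\asymp\mu_j^\nu\rho_j^{2-n}$.

\subsection{One bubble}

For $j\ne*$ let $R_j=LU_j-U_j^p$, and let $Y_{ja}=\chi B_j^{p-1}\mu_j\,\partial B_j/\partial z_j^a$ for $0\le a\le n$. Let $Y_{*a}=Le_a$, where $(e_a)$ is an orthonormal basis of $E_v$. Then $Y_{ja}=\tO(U_j^p)$. The form $J''(U_j)$ is uniformly nondegenerate under the constraints $\int Y_{ja}\psi=0$. For $j=*$ this is Lemma \ref{base}. For $j\ne*$ it follows from the nondegeneracy of $B_z$ by rescaling, since $\mu_j\to0$.

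The following lemma is proved in Section \ref{aux}.

\begin{lemma}\label{one}
Let $j\ne*$.
\begin{itemize}
\item[(a)] On $|y|\le\varrho$ we have $\varrho^i|\partial^i(\hat g-\delta)|\lesssim\varrho^2\|\W\|_{0,\varrho}$ for each $i$, where $\delta$ is the Euclidean metric.
\item[(b)] $R_j$ is a linear combination of the components of $\ba_j$ with coefficients $\tO(\mu_j^{1/2}\rho_j^{-\nu-5/2})$. Also $J(U_j)-J_\infty$ is a quadratic form in $\ba_j$ with coefficients $\tO(1)$.
\item[(c)] Under the constraints $\int Y_{ja}\psi=0$, the critical value $\mathfrak s_j$ of
\[
\psi\mapsto J(U_j)-J_\infty+\int R_j\psi+\tfrac12J''(U_j)(\psi,\psi)
\]
satisfies $\mathfrak s_j\le-c|\ba_j|^2+C\mu_j^{2D+2}$.
\end{itemize}
\end{lemma}

\subsection{Energy of the approximate solution}

For positive numbers $u_j$ put $u=\sum\sigma_ju_j$, $V=\sum u_j$, $\Theta=V-\max u_j$, and
\[
\NN=\tfrac1{2^*}|u|^{2^*}-\tfrac1{2^*}\sum_ju_j^{2^*}-\sum_{i\ne j}\sigma_i\sigma_ju_i^pu_j .
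\]
Regard these as functions of $(\log u_j)$, with the maximum norm. Then:
\begin{itemize}
\item[(P)] $\NN$ and its first two differentials are $O(V\Theta^p)$. The function $f(u)-\sum\sigma_ju_j^p$ and its first differential are $O(V^{p-1}\Theta)$.
\end{itemize}
Indeed, if $\Theta\ge V/4$ each term can be estimated separately. Otherwise one $u_i$ dominates. We expand around $\sigma_iu_i$, and use $\sum_{j\ne i}u_j^p\le\Theta^p$ and $V^{p-1}\Theta^2\le V\Theta^p$.

For $u_j=B_j$ on $\R^n$, and for $u_j=U_j$ on $M$, we claim that
\begin{equation}\label{ints}
\begin{gathered}
\int V\Theta^p\lesssim\eps/k,\qquad\|V^{p-1}\Theta\|_{\frac{2n}{n+2}}\lesssim k^{-n/2},\\
\Big\|f'(u)-p\sum u_j^{p-1}\Big\|_{n/2}=o(1).
\end{gathered}
\end{equation}
The last integrand is bounded by a multiple of the sum of the $u_j^{p-1}$ with the largest term omitted. All three majorants are monotone in the $u_j$, so it suffices to treat the $B_j$. By conformal invariance we compute on $\Sp^n$, where $B_0\asymp1$ and $B_j\asymp\eps(k^{-2}+|x-x_j|)^{2-n}$. Let $\varsigma$ be the distance to the nearest bead. Then
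\[
\begin{cases}V\lesssim(k\varsigma)^{2-n},\ \ \Theta\lesssim1&\text{if }\varsigma\le1/k,\\ V\lesssim1,\ \ \Theta\lesssim(k\varsigma)^{3-n}&\text{if }\varsigma\ge1/k.\end{cases}
\]
The third majorant is $O(\min\{1,(k\varsigma)^{-3}\})$. The set $\{\varsigma\le t\}$ has volume $O(\min\{kt^n,t^{n-1}\})$. For $n\ge7$ it follows that $\int V\Theta^p$ and $\int(V^{p-1}\Theta)^{2n/(n+2)}$ are both $O(k^{1-n})$. This proves \eqref{ints}.

The interaction energy of the flat configuration is
\[
\E(\varphi,w)=-\sum_{i<j}\sigma_i\sigma_j\int_{\R^n}B_i^pB_j-\int_{\R^n}\NN(B).
\]
By M\"obius invariance it depends only on $(\varphi,w)$. We define $\E_k(\varphi)=\E(\varphi,0)$.

\begin{lemma}\label{flat}
There is $c_1>0$ such that $\E-c_1\G$ and its first derivative in $w$ are $O(\eps/k)$, and its second derivative is $o(\eps)$.
\end{lemma}

\begin{proof}
Making two bubbles concentric by a M\"obius map shows that $\int B_i^pB_j=c\kappa_{ij}^{n-2}(1+O(\kappa_{ij}^2))$. This expansion can be differentiated in $\log\kappa_{ij}$. By \eqref{sph},
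\[
\kappa_{0j}^{-2}=\frac{2\sqrt{1+\delta_j^2}}{\delta_j},\qquad\kappa_{ij}^{-2}=\frac{2\sqrt{1+\delta_i^2}\sqrt{1+\delta_j^2}-2x_i\cdot x_j}{\delta_i\delta_j}.
\]
So the first sum in $\E$ is $c_1\G$, with $c_1=4^{-\nu}c$, plus errors $O(\kappa_{ij}^n)$. For pairs on different strands the errors add up to $O(k^{-n-1})$, and each derivative costs a factor $\ell_1$. For the other pairs they add up to $O(\eps/k)$, and derivatives cost a bounded factor.

It remains to estimate $\int\NN$, which we do on $\Sp^n$. Transport the beads $x_j$ as in Lemma \ref{transport}. Extending the velocities from each strand separately and cutting off, we can arrange that the Lipschitz constant is $O(1)$ within distance $2c_0\tau$ of each strand and $O(\ell_1)$ elsewhere. By (P) and \eqref{ints}, $\int\NN$ is $O(\eps/k)$ and its second derivative is $O(\ell_1^2\eps/k)=o(\eps)$.

The first derivative needs more care. Let $\psi_j$ be a cutoff function of $k|x-x_j|$, equal to $0$ near $x_j$ and to $1$ for $|x-x_j|\ge1/k$. Put
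\[
\NN_1=\NN-B_0\sum_{j\in I}\psi_jB_j^p .
\]
The integral of each subtracted term depends only on $t_j$. It is $O(k^{-n})$, and so is its derivative. So it suffices to treat $\NN_1$.

Let $V_1=\sum_{j\in I}B_j$, and let $V_2(x)$ be the same sum over the beads with $|x-x_j|\ge c_0\tau$. For such a bead,
\[
\frac{\partial\NN_1}{\partial B_j}=f(u)-\sum_i\sigma_iB_i^p-pB_j^{p-1}(V_1-B_j)=O(V_1).
\]
Where $\varsigma\ge c_0\tau$ we also have $\NN_1=O(V_1V_2)$. The factor $\ell_1$ arises only from these beads, and from the Jacobian on $\{\varsigma\ge c_0\tau\}$. All other contributions are $O(\eps/k)$ by (P) and \eqref{ints}. Since $V_2\lesssim(k\max\{\varsigma,\tau\})^{3-n}$,
\[
\ell_1\int V_1V_2\lesssim\ell_1\eps k\tau^4\lesssim\eps/k.\qedhere
\]
\end{proof}

\begin{lemma}\label{energy}
We have
\[
J(U)=J(v)+\sum_{j\ne*}J(U_j)+\E+J'(v)(U-v)+\mathcal R_1,
\]
where $|\mathcal R_1|+\ell^{-1}|\partial_s\mathcal R_1|\lesssim k^{-n}$ and $|\partial_s^2\mathcal R_1|\lesssim\ell^2\eps/k$.
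\end{lemma}

\begin{proof}
Order the indices with $*$ last, and put $R_*=Lv-v^p$. Then
\[
J(U)=\sum_jJ(U_j)+\sum_{i<j}\sigma_i\sigma_j\Big(\int R_jU_i-\int U_i^pU_j\Big)-\int\NN(U).
\]
The terms with $R_*$ add up to $J'(v)(U-v)$. To estimate the others, let
\[
\eta(\varrho)=\min\big\{1,\ \varrho^2,\ k^{-2}\big((\varrho/r)^2+(\varrho/r)^{D+1}\big)\big\}.
\]
After rescaling the ball $|y|\le\varrho$ to unit size, $\hat g$ is $O(\eta(\varrho))$-close to the Euclidean metric in every $C^i$ norm. In case (I) this holds because $r\asymp1/k$. In case (II) it follows from Lemma \ref{one}(a) and \eqref{small}. In both cases $\eta(1)\gtrsim1$. The construction of $U_j$ is smooth in the metric, commutes with scaling, and gives $B_j$ in the flat case. So for $j\ne*$,
\[
\log\frac{U_j}{B_j}=\tO\big(\eta(r_j+|y|)\big),\qquad R_j=\tO\Big(\frac{\eta(r+|y|)}{(r+|y|)^2}\,U_j\Big).
\]
Likewise $\log(v/B_*)$ and the logarithm of the volume density are $\tO(\eta(\lambda+|y|))$. The parts of $M$ and $\R^n$ outside the chart are covered by the same estimates, since $\eta\asymp1$ there.

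Let $i,j\ne*$. Splitting the integrals at $|y|=C(r_i+r_j)$, and using $D+1<n-2$, we obtain
\[
\int B_i^pB_j\,\eta(r_i+r_j+|y|)+\int B_iB_j\frac{\eta(r+|y|)}{(r+|y|)^2}\lesssim k^{-2}\kappa_{ij}^{n-2}\frac{r_i^2+r_j^2}{r^2}.
\]
Now $\sum_i\kappa_{ij}^{n-2}$ is $O(\eps)$ for a bead $j$, and $O(k\eps)$ for $j=0$. By \eqref{geom}, $k\lambda^2+\sum r_j^2\lesssim r^2$. So these errors add up to $\tO(k^{-n})$. Replacing $\int U_i^pv$ by $\int B_i^pB_*$ costs $\tO(\mu_i^\nu r^2)$, and in case (I) these also add up to $\tO(k^{-n})$.

Finally, both integrals of $\NN$ are $\tO(\eps/k)$. To compare them, apply (P) to $B_j^{1-t}U_j^t$ for $0\le t\le1$. Their difference, and $\ell^{-1}$ times its derivative, are
\[
\lesssim\int\eta(r+|y|)V\Theta^p.
\]
The region $|y|\le Cr$ contributes $O(k^{-2}\eps/k)$. Outside it, $V\Theta^p\lesssim\eps^p|y|^{-n-2}$ in case (I), and $V\Theta^p\lesssim(r/k)^n|y|^{-2n}$ in case (II). This contributes $O(k^{-n-2}\log k)$.
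\end{proof}

\subsection{Linear theory}

Let $\omega_j=\mu_j^{1/3}\rho_j^{-4/3}$. Then $U_j^{p-1}\lesssim\omega_j^2$. The functions $U_j^p/\omega_j$ and $\mu_j^{1/2}\rho_j^{-\nu-5/2}/\omega_j$ are bounded in $L^2$.

\begin{lemma}\label{linear}
For large $k$:
\begin{itemize}
\item[(a)] $\sum\|\omega_j\phi\|_2^2\lesssim\|\phi\|^2$, and dually $\|\sum\omega_j\psi_j\|_{H^{-1}}^2\lesssim\sum\|\psi_j\|_2^2$.
\item[(b)] The map $(\phi,c)\mapsto\big(J''(U)\phi-\sum c_{ja}Y_{ja},\,(\int Y_{ja}\phi)\big)$ has a uniformly bounded inverse. Finite sequences carry the Euclidean norm.
\item[(c)] Under all the constraints $\int Y_{ja}\phi=0$, the critical value of
\[
\sum_{j\ne*}\Big(J(U_j)-J_\infty+\sigma_j\int R_j\phi\Big)+\tfrac12J''(U)(\phi,\phi)
\]
is $\sum\mathfrak s_j+o(A^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T_j\colon H^1\to L^2$ be multiplication by $\omega_j$. It is uniformly bounded by Hardy's inequality, and $T_iT_j^*=\omega_iL^{-1}\omega_j$. Write $\mathsf d=\operatorname{dist}(y,y')$. The triangle inequality gives $\sqrt{\mu_i\mu_j}\lesssim\kappa_{ij}(\rho_i(y)+\mathsf d+\rho_j(y'))$. So the kernel of $T_iT_j^*$ is bounded by $C\kappa_{ij}^{2/3}$ times the sum of the three kernels
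\[
\rho_i(y)^{-a}\,\mathsf d^{\,a+b-n}\,\rho_j(y')^{-b},\qquad(a,b)=(\tfrac23,\tfrac43),\ (\tfrac43,\tfrac43),\ (\tfrac43,\tfrac23).
\]
Each is bounded on $L^2$, wherever the centers are. Indeed, in $\R^n$ the Riesz potential of order $a+b$ is the product of those of orders $a$ and $b$, and the fractional Hardy inequality applies to each factor. Since $\sum_{i\ne j}\kappa_{ij}^{4/3}\lesssim k^{-1/3}$, the operator matrix $(T_iT_j^*)$ differs from its diagonal part by $o(1)$. This proves (a).

By \eqref{ints} we may replace $f'(U)$ by $p\sum U_j^{p-1}$ in (b) and (c). To solve the linear equation with right side $L\phi_0-\sum_{j\ne*}\sigma_jR_j$, put $\phi=\phi_0+\sum T_j^*\psi_j$. The equation becomes
\[
\psi_j=pU_j^{p-1}\omega_j^{-2}\,T_j\phi+\omega_j^{-1}\Big(\sum_ac_{ja}Y_{ja}-\sigma_jR_j\Big),
\]
where the last term is omitted for $j=*$. The constraints prescribe $\int\omega_j^{-1}Y_{ja}T_j\phi$. This system for $(\psi_j,c_{ja})$ is coupled only through
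\[
T_j\phi=T_j\phi_0+\sum_iT_jT_i^*\psi_i .
\]
If the terms $i\ne j$ are dropped, it splits into the problems for single bubbles, which are uniformly solvable. A Neumann series gives (b). When $\phi_0=0$, it also shows that $(T_j\phi)$ differs by $o(A)$ from the solution of the split system. The quadratic problem in (c) has critical value $\frac12\sum\sigma_j\int\omega_j^{-1}R_jT_j\phi$ plus its constant term, so (c) follows.
\end{proof}

\subsection{The reduced functional}

\begin{proof}[Proof of Theorem \ref{red}]
The assertions on $\E_k$ follow from Lemma \ref{flat} and Theorem \ref{nondeg}(a).

\emph{Step 1: the correction.} By \eqref{ints} and Lemmas \ref{one}(b) and \ref{linear}(a), $\|J'(U)-J'(v)\|\lesssim A$. Also $\|J''(U+\phi)-J''(U)\|\lesssim\|\phi\|^{p-1}$, because $p<2$. By Lemma \ref{linear}(b) and the contraction principle, there is a unique small solution of
\begin{equation}\label{LS}
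J'(U+\phi)-J'(v)=\sum c_{ja}Y_{ja},\qquad\int Y_{ja}\phi=0,
\end{equation}
and $\|\phi\|+|c|\lesssim A$. Put $F(\xi,w)=J(U+\phi)-J_0-mJ_\infty$.

The number $\mathcal R_2=J(U+\phi)-J(U)$ is the critical value in $(\phi,c)$ of
\begin{gather*}
\mathcal J=\tfrac12\|\phi\|^2+\sum_{j\ne*}\sigma_j\int R_j\phi-\int\mathcal Q-\sum c_{ja}\int Y_{ja}\phi,\\
\mathcal Q=\tfrac1{2^*}|U+\phi|^{2^*}-\tfrac1{2^*}|U|^{2^*}-\sum_j\sigma_jU_j^p\phi .
\end{gather*}
It is a nondegenerate critical value of a $C^2$ function, so $F$ is $C^2$. Denote by $d$ the differential in $(\phi,c)$. After the change of variables $\Psi_s$,
\[
\partial_s\mathcal R_2=\partial_s\mathcal J,\qquad\partial_s^2\mathcal R_2=\partial_s^2\mathcal J-(d^2\mathcal J)^{-1}(d\partial_s\mathcal J,d\partial_s\mathcal J).
\]
As in (P), use Taylor's formula where $\Theta+|\phi|\le V/4$, and estimate term by term elsewhere. With $\mathcal P=V^{p-1}(\Theta+|\phi|)+|\phi|^p$ this gives
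\begin{gather*}
|\partial_s^l\mathcal Q|\lesssim\ell^l\mathcal P|\phi|,\qquad|\partial_\phi\partial_s^l\mathcal Q|\lesssim\ell^l\mathcal P\qquad(l=0,1),\\
|\partial_s^2\mathcal Q|\lesssim\ell^2\big(\mathcal P|\phi|+V\Theta^p\big).
\end{gather*}
Since $V^{p-1}\lesssim\sum\omega_j^2$, we have $\|\mathcal P\|_{H^{-1}}\lesssim A$.

Along a curve in $w$, Theorem \ref{detect}(a) and Lemmas \ref{one}(b) and \ref{linear}(a) give
\[
\Big\|\partial_s^l\sum_{j\ne*}\sigma_jR_j\Big\|_{H^{-1}}\lesssim\ell_2^lA,\qquad\Big|\partial_s^l\sum_{j\ne*}\big(J(U_j)-J_\infty\big)\Big|\lesssim\ell_2^lA^2 .
\]
The terms with $Y_{ja}$ are estimated by Lemma \ref{linear}(a). Together with Lemma \ref{energy}, we obtain
\begin{equation}\label{F}
F=\Gamma(v)+\E(\varphi,w)+J'(v)(U-v)+\mathcal R,
\end{equation}
where $|\mathcal R|\lesssim A^2$ and
\[
\|\partial_w\mathcal R\|\lesssim\ell_2A^2=o(\eps/k),\qquad\|\partial_w^2\mathcal R\|\lesssim\ell_2^2A^2+\ell_1^2\eps/k=o(\eps).
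\]
Along a curve in $v$, the same argument with Theorem \ref{detect}(b) gives
\begin{equation}\label{Rv}
\|\partial_v\mathcal R\|\lesssim A^2\qquad\text{if }\|w\|\lesssim1/k .
\end{equation}
The function $Lv-v^p$ lies in $LE$ and has size $O(\sqrt\eps)$, by Lemma \ref{base}. In case (I), $\sum_{j\ne*}\int U_j\lesssim\eps$. So along curves in $w$ we have $J'(v)(U-v)=\tO(\eps^{3/2})$, and $\eps^{3/2}=o(k^{-n})$.

\emph{Step 2: elimination of $w$.} By Lemma \ref{flat} and Theorem \ref{nondeg}(a),
\[
\|\partial_wF(\xi,0)\|\lesssim\eps/k,\qquad\partial_w^2F=c_1\G''(0)+o(\eps)\ \text{ on }\mathcal B_\varphi .
\]
Hence $F(\xi,\cdot)$ has a unique critical point $w(\xi)\in\mathcal B_\varphi$. It is $C^1$ in $\xi$, and $\|w(\xi)\|\lesssim1/k$. Define
\[
\Phi(\xi)=F(\xi,w(\xi))=F(\xi,0)+O(k^{-n}).
\]
By Taylor's formula, \eqref{ints} and Lemma \ref{linear}(c),
\[
\mathcal R=\sum\mathfrak s_j+O(k^{-n/2}A)+o(A^2).
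\]
The sum $\sum_{j\ne*}\mu_j^{2D+2}$ is $O(k^{-4D-4})=O(k^{-n})$ in case (I), and $o(A^2)$ in case (II). So Lemma \ref{one}(c) gives (b).

\emph{Step 3: proof of (c).} By Lemma \ref{base}(a), $J'(v)(U-v)=d\Gamma(v)\psi$, where $\psi$ is the projection of $U-v$ to $T_v\Sigma$ along $E_v^\perp$. Both $\psi$ and $\partial_v\psi$ are $O(\eps)$. In local coordinates on $\Sigma$, \eqref{F} and \eqref{Rv} give
\[
\partial_v\Phi=d\Gamma(v+\psi)+O(Kk^{-n}),\qquad\Gamma(v+\psi)=\Gamma(v)+o(k^{-n}).
\]
If $\Gamma(v)\ge k^{-n}$, then $|d\Gamma(v+\psi)|\gtrsim k^{-n(1-\vartheta)}$. So $\partial_v\Phi\ne0$ for large $k$.

\emph{Step 4: proof of (a).} The function $U+\phi$ depends only on $v$, $q$, $\lambda$ and the $z_j$ with $j\in I\setminus\{*\}$. We claim that the map from $(\xi,w)$ to these data is a submersion. The derivative of $\Xi$ in $R$ is $O(k\max|w_j'|)=o(1)$, so $R\mapsto Re^{-\Xi}$ is a diffeomorphism. In case (II) the claim is then Theorem \ref{nondeg}(b). In case (I) we restrict that submersion to the preimage of $\{\tilde x_*=\bn\}$, and replace the coordinate $t_*$ by $\lambda$.

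So at a critical point of $\Phi$, $J(U+\phi)$ is stationary under all variations of these data. Use as coordinates $v$, the numbers $\log\mu_j$, and the centers of the bubbles in $M$, measured in units of $\mu_j$. There are as many coordinates $\pi_{ib}$ as functions $Y_{ja}$. Consider the matrix
\[
\int Y_{ja}\frac{\partial(U+\phi)}{\partial\pi_{ib}}=\int Y_{ja}\frac{\partial U}{\partial\pi_{ib}}-\int\frac{\partial Y_{ja}}{\partial\pi_{ib}}\phi .
\]
Its diagonal blocks are uniformly invertible. Its other entries are $O(\kappa_{ij}^{n-2})$, with an additional $O(\lambda)$ in the $n$ columns which move $q$, because $\hat g$ depends on $q$. The squares of these entries add up to $o(1)$, so the matrix is invertible. By \eqref{LS} and Lemma \ref{base}(a), $J'(U+\phi)$ is a linear combination of the $Y_{ja}$. Hence it vanishes.
\end{proof}

\section{Variational principle}\label{s6}

We prove Theorem \ref{var} separately in the two cases.

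\begin{proof}[Proof of Theorem \ref{var} in case \textup{(I)}]
Write $\xi=(v,\xi')$. The variable $\xi'=(q,R,\varphi)$ ranges over a closed manifold. Fix $v_0\in\mathcal M$, and put $A_0(\xi')=A(v_0,\xi')$. By Theorem \ref{detect}(b), $A(\xi)\asymp A_0(\xi')$. For a large constant $K_0$ let
\[
\mathcal D=\Sigma_\eps\times\{A_0^2\le K_0k^{-n}\},\qquad\Sigma_\eps=\{\Gamma\le\eps\}.
\]
This compact set consists of $K$-admissible parameters, with $K=CK_0$. By Lemma \ref{base}(b), $\Sigma_\eps$ is a compact manifold, possibly with boundary.

Let $e_k=\E_k(\varphi_0)$ be the maximum of $\E_k$, and choose $\xi_0'=(q_0,R_0,\varphi_0)$. At $q_0$ we have $\|\W\|_{0,r}=r^{D-1}$. So $|\ba|\lesssim k^{-D-3}\le k^{-n/2}$ on $\Sigma_\eps\times\{\xi_0'\}$. By Theorem \ref{red}(b) there is $C_1$, independent of $K_0$, with
\begin{equation}\label{link}
\begin{aligned}
\Phi&>e_k-C_1k^{-n}&&\text{on }\Sigma_\eps\times\{\xi_0'\},\\
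\Phi&<e_k+C_1k^{-n}&&\text{on }\mathcal D\cap\{v=v_0\}.
\end{aligned}
\end{equation}
Let $\mathcal Z=\{\xi\in\mathcal D:|\Phi-e_k|\le C_1k^{-n}\}$. It does not meet $\{\Gamma=\eps\}$, since $\Phi\ge e_k+\eps-o(\eps)$ there. On $\mathcal Z\cap\{A_0^2=K_0k^{-n}\}$, Theorem \ref{red}(b) gives $\Gamma\ge k^{-n}$ if $K_0$ is large. So $\partial_v\Phi\ne0$ on that set, by Theorem \ref{red}(c).

Suppose that $\Phi$ has no critical point in $\mathcal Z$. A partition of unity gives a smooth vector field $X$ such that:
\begin{itemize}
\item $d\Phi(X)\ge0$ on $\mathcal D$, and $d\Phi(X)\ge1$ on $\mathcal Z$;
\item $X=0$ near $\{\Gamma=\eps\}$;
\item $X$ is tangent to the factor $\Sigma$ near $\{A_0^2=K_0k^{-n}\}$.
\end{itemize}
Its flow preserves $\mathcal D$. In finite time it carries $\Sigma_\eps\times\{\xi_0'\}$ into $\{\Phi>e_k+C_1k^{-n}\}$. Projecting to $\Sigma_\eps$, we get a map of $\Sigma_\eps$ to itself which is homotopic to the identity relative to the boundary. It has degree one modulo two, so it takes the value $v_0$. This contradicts \eqref{link}.
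\end{proof}

In case (II) we must also keep $\lambda$ away from zero. This uses the following lemma, proved in Section \ref{aux}.

\begin{lemma}\label{moment}
Let $Q$ be a sign-changing finite energy solution of $-\Delta Q=f(Q)$ on $\R^n$. Let $\mathsf W\ne0$ be an algebraic Weyl tensor, and put $H_{ab}=\mathsf W_{acbd}y_cy_d$. Then $\int H(\nabla Q',\nabla Q')$ takes both signs as $Q'$ ranges over the M\"obius images of $Q$. Its sign is unchanged by translations and dilations of $Q'$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{var} in case \textup{(II)}]
The reduction of Section \ref{s5} applies also to $\R^n$, with $\chi=1$, $U_j=B_j$ and $R_j=0$. It is then M\"obius invariant, so it gives functions $w_0(\varphi)$ and $\Phi_0(\varphi)=\E_k(\varphi)+O(k^{-n})$. Let $\varphi_0$ be a maximum point of $\Phi_0$. By Theorem \ref{red}(b) we can fix $K$ so that
\begin{equation}\label{bdry}
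\Phi<\Phi_0(\varphi_0)\qquad\text{where }A(\xi)^2=Kk^{-n}.
\end{equation}

Now fix a large $k$ and let $\lambda\to0$; constants may depend on $k$. All $\xi$ with small $\lambda$ are admissible. Let $Q$ be the function $\sum\sigma_jB_j+\phi$ of the flat reduction, for $\lambda=1$, the given $(R,\varphi)$, and $w=w_0(\varphi)$. By elliptic regularity on $\Sp^n$, $|\nabla^iQ|\lesssim(1+|y|)^{2-n-i}$ for $i\le2$. Put $Q_\lambda=\chi\lambda^{-\nu}Q(\cdot/\lambda)$. Since $\hat g=\delta+O(|y|^2)$ and $n\ge7$, the function $Q_\lambda-U$ solves \eqref{LS} at $w=w_0(\varphi)$ up to errors $O(\lambda^2)$. Hence
\[
\|U+\phi-Q_\lambda\|=O(\lambda^2),\qquad\partial_wF(\xi,w_0)=O(\lambda^2),\qquad\Phi(\xi)=F(\xi,w_0)+O(\lambda^4).
\]
In particular
\begin{equation}\label{lim}
\Phi(\xi)\to\Phi_0(\varphi)\le\Phi_0(\varphi_0)\quad\text{uniformly as }\lambda\to0 .
\end{equation}

Take $\varphi=\varphi_0$. By the flat version of Theorem \ref{red}(a), $Q$ is then an exact sign-changing solution. So $J'(Q_\lambda)=O(\lambda^2)$ and $J(U+\phi)=J(Q_\lambda)+O(\lambda^4)$. In our coordinates
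\[
\hat g_{ab}=\delta_{ab}-\tfrac13\W_{acbd}(q)y_cy_d+O(|y|^3),\qquad S_{\hat g}(0)=0 .
\]
Therefore
\[
\Phi(\xi)=\Phi_0(\varphi_0)+\frac{\lambda^2}6\int_{\R^n}\W_{acbd}(q)\,y_cy_d\,\partial_aQ\,\partial_bQ+o(\lambda^2).
\]
In case (II) there is $q$ with $\W(q)\ne0$. As $R$ varies, $Q$ runs through a whole M\"obius orbit, up to translations and dilations. By Lemma \ref{moment} we can choose $R$ so that the integral is positive. Thus the supremum of $\Phi$ over the admissible set exceeds $\Phi_0(\varphi_0)$.

By \eqref{small}, the admissible parameters with $\lambda$ bounded below form a compact set. By \eqref{bdry} and \eqref{lim}, the supremum is attained at an interior point.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}\label{aux}

\begin{proof}[Proof of Lemma \ref{base}]
We have $Y(M,g)<Y(\Sp^n)$, so $\mathcal M$ is nonempty and compact in $C^\infty$; see \cite{LP}. Let $E$ be spanned by sufficiently many eigenfunctions of $L_g$. Then $J''(v)$ is uniformly positive on $E^\perp$ for $v\in\mathcal M$. Since $J''(v)(v,v)<0$, the form $J''(v)$ is nondegenerate on $E^\perp\oplus\R v=E_v^\perp$.

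Let $\Sigma$ be the set of $v$, in a small $C^{2,1/2}$ neighborhood of $\mathcal M$, with $J'(v)|_{E^\perp}=0$ and $J'(v)v=0$. These equations are real analytic on positive functions. At points of $\mathcal M$, their linearization is an isomorphism on $E_v^\perp$. So $\Sigma$ is a finite dimensional analytic manifold satisfying (a). Its elements are smooth by elliptic regularity.

The manifold $\Sigma$ lies in the Nehari manifold. There the minimum of $J$ is $J_0$, and the positive minimizers form $\mathcal M$. This gives the first assertions of (b), after shrinking $\Sigma$. The lower bound for $|d\Gamma|$ is \L ojasiewicz's inequality. The upper bound holds near a compact zero set for every nonnegative $C^2$ function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{one}]
Let $\mathcal V$ be the space of polynomial symmetric tensors $H$, with terms of degrees $2$ to $D+1$, such that $\operatorname{tr}H=0$ and $H(Y)Y=0$. We first show that the linearized Weyl operator is injective on $\mathcal V$.

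Let $H$ be homogeneous of degree $e$ and in its kernel. By the linearized Weyl--Schouten theorem, $H_{ab}=\partial_aX_b+\partial_bX_a+\psi\delta_{ab}$, with homogeneous polynomials $X$ and $\psi$. The condition $H(Y)Y=0$ reads $eX+\nabla(X\cdot Y)+\psi Y=0$. It implies $X\cdot Y=-\psi|Y|^2/(2e+2)$. Substituting this in $\operatorname{tr}H=0$ gives
\[
|Y|^2\Delta\psi+(n-2)e(e-1)\psi=0 .
\]
The eigenvalues of $|Y|^2\Delta$ on homogeneous polynomials are nonnegative. So $\psi=0$, and then $X=0$.

Write the conformal normal metric at $y_j$ as $\exp(h(Y))$. Then $h(Y)Y=0$ and $\operatorname{tr}h=O(|Y|^{2n})$. Let $H_e$ be the Taylor term of $h$ of degree $e$. The Taylor term of degree $e-2$ of the Weyl tensor is the linearized Weyl tensor of $H_e$, plus a polynomial without constant term in $H_2,\dots,H_{e-1}$. By injectivity and induction, for $e\le D$ the coefficients of $H_e$ are linear combinations of the $\partial^i\W(y_j)$ with $i\le e-2$. The coefficients of these combinations are smooth in $q$ and $y_j$. The rest of $h$ is smooth and $O(|Y|^{D+1})$. The same argument at $q$ proves (a).

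Let $S$ be the scalar curvature of $\exp h$, and put $B=B_{(0,\mu_j)}$ and $c_n=\frac{n-2}{4(n-1)}$. Since $B$ is radial,
\begin{gather*}
R_j=c_n\chi\Omega_j^pSB+\tO(\mu_j^\nu),\\
J(U_j)-J_\infty=\frac{c_n}2\int_{|Y|<c}SB^2\,dY+\tO(\mu_j^{n-2}).
\end{gather*}
A term of $h$ of degree $e\le D+1$ contributes to $R_j$ a component of $\ba_j$ times $\tO(\mu_j^{\nu-e}\rho_j^{e-n})$. As $e\le\nu-\frac12$, this gives the first part of (b).

Up to negligible trace terms, $S$ is $\partial_a\partial_bh_{ab}$ plus terms at least quadratic in $h$. The integral of $\partial_a\partial_bh_{ab}$ over each ball centered at $0$ is a trace term, because $Y_a\partial_bh_{ab}=-\operatorname{tr}h$. The quadratic terms give integrals which converge after rescaling, because $2D+2<n-2$. This proves (b).

Suppose that (c) fails. By (b), $|\mathfrak s_j|\lesssim|\ba_j|^2$. So there is a sequence with $\mu_j\to0$, $\mu_j^{D+1}=o(|\ba_j|)$ and $\liminf\mathfrak s_j/|\ba_j|^2\ge0$. Along a subsequence, $h(\mu_jY)/|\ba_j|$ converges to some $H\in\mathcal V$. We have $H\neq0$, since the jets of $h$ control those of $\W$. By dominated convergence, $\mathfrak s_j/|\ba_j|^2\to\mathsf Q(H)$. Here $\mathsf Q(H)$ is the constrained critical value in $\psi$ of the coefficient of $s^2$ in $J_{\exp(sH)}(B_{(0,1)}+s\psi)$. It remains to show that $\mathsf Q(H)<0$.

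First let $H$ be trace-free and compactly supported, and pass to the round metric $B_{(0,1)}^{2/\nu}\delta$. The functional becomes
\[
g'\mapsto\frac{c_n}2\int S_{g'}\,dV_{g'}-\frac1{2^*}\operatorname{Vol}(g'),
\]
for which the round metric is critical. Its Hessian vanishes on Lie derivatives. It splits into a conformal part and a transverse traceless part, and it is negative definite on the latter \cite[Chapter 4]{Be}. Taking the critical value in $\psi$ removes the conformal part; the constraints only select a complement of its kernel. So $\mathsf Q(H)\le-c\|H^{TT}\|^2_{L^2(\Sp^n)}$.

For $H\in\mathcal V$ all the integrals converge, since $D+1<\nu$, and the inequality follows by cutting off. If $H^{TT}=0$, then $H$ is the trace-free part of a Lie derivative. Its linearized Weyl tensor vanishes, so $H=0$. This proves (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
Let $\mathsf T$ be the trace-free part of $n\,dQ\otimes dQ-(n-2)Q\nabla^2Q$. It is $O(|y|^{2-2n})$ at infinity. The equation gives $Q\nabla\Delta Q=p\,\Delta Q\,\nabla Q$, from which $\operatorname{div}\mathsf T=0$. Since $H$ is trace-free and divergence-free,
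\[
\int H\cdot\mathsf T=(2n-2)\int H(\nabla Q,\nabla Q).
\]
The moments of order zero and one of a symmetric divergence-free tensor with this decay vanish. This gives the last assertion.

The representation of $O(n)$ on Weyl tensors is irreducible and nontrivial. So the average of our integral over the rotations of $Q'$ is zero. If the integral does not take both signs, it therefore vanishes for all $Q'$, and then for all Weyl tensors $\mathsf W$.

Where $Q\ne0$, the tensor $\mathsf T$ is a constant multiple of $Q^2$ times the trace-free Ricci tensor of $|Q|^{2/\nu}\delta$. So it is conformally covariant. For $Q'=|y|^{2-n}Q(b+y/|y|^2)$ we obtain
\[
\int\mathsf W_{acbd}\frac{y_cy_d}{|y|^4}\,\mathsf T_{ab}(b+y)\,dy=0\qquad\text{for all points }b\in\R^n .
\]
The kernel is $-\frac12\mathsf W_{acbd}\partial_c\partial_d\log|y|$. Taking Fourier transforms gives $\mathsf W_{acbd}\xi_c\xi_d\hat{\mathsf T}_{ab}(\xi)=0$ for every frequency $\xi\ne0$.

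The matrix $\hat{\mathsf T}(\xi)$ is trace-free and annihilates $\xi$. Let $P$ be any real symmetric matrix with these two properties. The Kulkarni--Nomizu product of $P$ with $|\xi|^{-2}\xi\otimes\xi-\frac1{n-2}\delta$ is a Weyl tensor, and for it $\mathsf W_{acbd}\xi_c\xi_d$ is a nonzero multiple of $P_{ab}$. Hence $\mathsf T=0$.

It follows that the Hessian of $Q^{-1/\nu}$ is a multiple of the identity on $\{Q>0\}$. So on each component of this set, $Q^{-1/\nu}$ is a polynomial of degree at most two. But $Q$ changes sign, so the component has a boundary point, at which $Q^{-1/\nu}$ tends to infinity. This is a contradiction.
\end{proof}

\end{document}
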